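\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\ka}{\kappa}
\newcommand{\les}{\lesssim}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
\textbf{\large Almost Critical Well-Posedness of Wave Maps from a Lipschitz Background and from Surfaces with Boundary}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study wave maps from $\RR\times M$, where $M$ is a compact surface, without any symmetry assumption. We prove that the Cauchy problem is locally well posed in $H^s\times H^{s-1}$ for every $1<s<3/2$, that is, down to the scaling exponent, when the metric on $M$ is only Lipschitz. Earlier results at this regularity need two derivatives of the metric. It follows that the same is true on every smooth compact surface with boundary, for the Neumann condition and, when the target is a symmetric space, for the Dirichlet condition. The main ingredient is a comparison of triangles with flat ones which gives pointwise bounds on kernels. No parametrix and no dispersive estimate is used.
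\end{abstract}

\section{Introduction}

Shahshahani \cite{Sh} studied symmetric wave maps on a smooth surface. This work treats arbitrary wave maps on a rough one. The domain is $\RR\times M$ with the metric $-dt^2+h$, where $M$ is a compact surface, and the target is a smooth closed Riemannian manifold $N$. We ask only that $h$ be Lipschitz. This is the regularity one gets by doubling a smooth surface with boundary, so boundary value problems are included. The scale invariant space of data is $\dot H^1\times L^2$, and we come arbitrarily close to it.

\medskip
\noindent\textbf{\emph{Main Result:}} \textit{Let $1<s<3/2$. The wave maps equation is locally well posed in $H^s\times H^{s-1}$ on every closed surface with a Lipschitz metric. The same holds on every smooth compact surface with boundary under the Neumann condition, and under the constant Dirichlet condition if $N$ is a symmetric space.}
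\medskip

The precise statements are Theorems \ref{closed} and \ref{boundary}.

\subsection{Background and History}

Let $H=-\Delta_h$, $\Box=\partial_t^2+H$, and
\[
Q(u,v)=\partial_tu\,\partial_tv-h^{ij}\partial_iu\,\partial_jv .
\]
Wave maps are the critical points of $\int(|\partial_tu|^2-|\nabla u|_h^2)$. In coordinates on the target, with Christoffel symbols $\Gamma$, they solve
\begin{equation}\label{WM}
\Box u^a+\Gamma^a_{bc}(u)\,Q(u^b,u^c)=0 .
\end{equation}
The null form $Q$ satisfies
\begin{equation}\label{null}
2Q(u,v)=\Box(uv)-u\Box v-v\Box u .
\end{equation}

On flat space, local well-posedness above the scaling exponent is due to Klainerman and Machedon \cite{KM} in three dimensions, and to Klainerman and Selberg \cite{KS} in all dimensions $n\geq2$. The critical theory was then developed by Tataru \cite{Tat1}, Tao \cite{Tao}, Sterbenz and Tataru \cite{StT}, and others.

On curved surfaces, equivariant maps were treated by Shatah and Tahvildar-Zadeh \cite{ST} for the round sphere and by Shahshahani \cite{Sh} for surfaces of revolution. Without symmetry, Lawrie \cite{La} obtained critical results in four dimensions. The closest work to ours is that of Gavrus, Jao and Tataru \cite{GJT}. They prove local well-posedness in two dimensions for $s>1$, for time dependent metrics with two derivatives in $L^2_tL^\infty_x$. For a product metric this means $h\in C^{1,1}$, which is what their wave packet parametrix needs.

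Below $C^{1,1}$ geodesics need not be unique and the flat Strichartz estimates fail \cite{SmT}. They also fail in convex domains \cite{Iv}. The estimates that survive for Lipschitz metrics and for general boundaries \cite{Tat2,BSS} give well-posedness of \eqref{WM} for $s>11/6$ by the usual argument. For concave boundaries the estimates of \cite{SS1} give $s>7/4$. Smith and Sogge \cite{SS2} proved null form estimates outside a strictly convex obstacle in three dimensions, at the level of $H^2$. As far as we know, no result near the scaling exponent was available for Lipschitz metrics, or for a domain such as the disc.

\subsection{General Outline}

The work has four parts.

\medskip\noindent Section 2: Function Spaces. We define wave Sobolev spaces by the spectral theorem, solve the linear equation in them, and describe them in coordinates.

\medskip\noindent Section 3: Triangle Comparison and Flux. We bound the relevant kernels pointwise by flat ones. We then prove a flux inequality for two waves that cross at a given angle.

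\medskip\noindent Section 4: Products. We show that the solution space is an algebra which acts on the space of source terms.

\medskip\noindent Section 5: Well-Posedness. We solve \eqref{WM} by iteration, and treat boundaries by reflection.

\subsection{Detailed Outline}

The difficulty met in \cite{Sh} is that the exact formulas of the round sphere are lost on a general surface. The remedy there has three steps. Triangles are compared with triangles of constant curvature. The comparison bounds the fundamental solution and its derivative pointwise by flat kernels. The null form is then controlled by an energy flux, as in \cite{CT}.

Our argument also involves triangles, kernel bounds and a flux, but of a different kind. A Lipschitz metric has no curvature bound, so Toponogov's theorem is not available for geodesic triangles. Our triangles lie in the cotangent planes, and their sides are the frequencies $\xi,\eta,\xi+\eta$ of two waves and of their product. The excess of such a triangle is the symbol of the null form. It is also the error made in replacing the generator of the wave flow by a vector field. Lemma \ref{triangle} compares the excess with that of a flat triangle, and Corollary \ref{kernels} gives the pointwise bounds.

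The comparison also shows that two waves meeting at angle $\te$ remain transversal over distances of order $\te$. On a time interval of that length, the flux inequality (Lemma \ref{flux}) gives the same bound for their product as in flat space. Adding up the intervals costs a factor $\te^{-1/2}$. In two dimensions the flat algebra estimate has exactly a factor $\te^{1/2}$ to spare. So every dyadic angle contributes the same amount, and the total loss is a logarithm of the lower frequency. Any $s>1$ pays for it.

Several tools come from elsewhere. The use of \eqref{null} together with an algebra property is from \cite{KM,KS}. Spaces of this type for variable coefficients appear in \cite{GT,GJT}. Matching the angle $\te$ with the time $\te$ is an idea of Smith and Sogge \cite{SS3}, also used in \cite{BSS}. The functional in Lemma \ref{flux} is of interaction Morawetz type. Such physical space arguments for bilinear estimates are developed in \cite{KRT,PV,IT,WZ}.

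\medskip\noindent\textbf{Notation.} We write $\jp{a}=(1+|a|^2)^{1/2}$. The norm $\|u\|$ is that of $L^2$ in space-time, and $\|u(t)\|$ is that of $L^2$ in space. Frequencies $\la,\nu$ are dyadic numbers $\geq1$. Constants may depend on $M,h,N$ and the exponents.

\section{Function Spaces}

Until Theorem \ref{boundary}, $M$ is a smooth closed surface and $h$ has Lipschitz coefficients. By elliptic regularity \cite[Chapters 8, 9]{GiT}, the self-adjoint operator $H$ has domain $H^2(M)$, and its eigenfunctions lie in $W^{2,p}$ for all $p<\infty$. Put $\Lambda=(1-\partial_t^2+H)^{1/2}$. By interpolation and duality,
\begin{equation}\label{sob}
\|\Lambda^au\|\approx\|u\|_{H^a(\RR\times M)},\qquad -1\leq a\leq2 .
\end{equation}
The operators $\Lambda$ and $\Box$ commute, and we define
\[
\|u\|_{X^{\sigma,\beta}}=\|\Lambda^\sigma\jp{\Box/\Lambda}^\beta u\| .
\]
If $\tau$ is the time frequency and $\gamma$ is the spectral value of $\sqrt H$, the weight is comparable to $(1+|\tau|+\gamma)^\sigma\jp{|\tau|-\gamma}^\beta$. The dual of $X^{\sigma,\beta}$ is $X^{-\sigma,-\beta}$.

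Fix $1<s<3/2$. Choose $0<\delta<1/20$ and $s'$ so that
\[
b:=\tfrac12+\delta,\qquad s+b<2,\qquad 1+10\delta<s'<s .
\]
Write $X^s=X^{s,b}$ and $Y^s=X^{s-1,b-1}$, and likewise for $s'$. From the weights we see that $\Box:X^s\to Y^s$, and that
\begin{equation}\label{embed}
H^2(\RR\times M)\subset X^s\subset C_tH^s\cap C^1_tH^{s-1},\qquad L^2_tH^{s-1}\subset Y^s .
\end{equation}
For $T\leq1$ let $X_T$ and $Y_T$ be the restrictions of $X^s$ and $Y^s$ to $[-T,T]\times M$.

\begin{lemma}\label{linear}
The solution of $\Box u=F$ with data $(u_0,u_1)$ satisfies, uniformly in $T\leq 1$,
\[
\|u\|_{X_T}\les\|u_0\|_{H^s}+\|u_1\|_{H^{s-1}}+\|F\|_{Y_T}.
\]
\end{lemma}

\begin{proof}
Extend $F$, and split it as $F_1+F_2$ according to whether $|\Box|<\Lambda$ or $|\Box|\geq\Lambda$. Then $\Box^{-1}F_2\in X^s$ and $F_1\in L^2H^{s-1}$, with norms $\les\|F\|_{Y^s}$. By \eqref{embed} the data of $w=u-\Box^{-1}F_2$ are controlled. For a cutoff $\chi(t)$, the energy inequality bounds $\chi w$ in $L^2H^s$ and $\Box(\chi w)$ in $L^2H^{s-1}$. These two norms dominate that of $X^s$, because $s+b<2$.
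\end{proof}

Call $(\sigma,\beta)$ \emph{admissible} if $0<\beta<1$ and $\beta-1<\sigma<2-\beta$. The pairs $(s,b)$ and $(1-s,1-b)$ are admissible, and so are those with $s'$ in place of $s$.

An admissible $X^{\sigma,\beta}$ is an interpolation space between some $H^{\sigma_0}$, $-1\leq\sigma_0\leq2$, and some
\[
X^{\sigma_1,1}=\{u\in H^{\sigma_1}:\Box u\in H^{\sigma_1-1}\},\qquad 0\leq\sigma_1\leq1 .
\]
Multiplication by a smooth cutoff is bounded on both endpoints. So is the transfer of the cut off function to any surface whose metric agrees with $h$ near the support of the cutoff. For product estimates we may therefore use a partition of unity. Until the end of Section 4 we assume that
\[
M=\RR^2,\qquad \nabla h\in L^\infty,\qquad \|h-I\|_{L^\infty}\leq\epsilon_0,
\]
where $\epsilon_0$ is a small absolute constant.

Let $\zeta=(\tau,\xi)$ be the space-time frequency. A function has \emph{frequency $\la$} if its Fourier transform is supported where $|\zeta|\approx\la$, or where $|\zeta|\les1$ if $\la=1$. Let $P_\la$ be a smooth Littlewood--Paley partition in $\zeta$. What we say about $P_\la$ applies to any smooth multiplier at scale $\la$ with such support. Define
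\[
\|u\|_{\la,\beta}=\|\jp{\Box/\la}^\beta u\| .
\]

With $\rho=\sqrt{\det h}$, the operator $L=\rho\Box$ has the symmetric form $\partial_\alpha G^{\alpha\beta}\partial_\beta$, where $G$ is Lipschitz. Let $p_\la$ be the kernel of $P_\la$. The kernel of $[L,P_\la]$ consists of terms $(G(y)-G(y'))\partial^2p_\la(y-y')$ and $O(|\partial p_\la(y-y')|)$. Hence for every $n$,
\begin{equation}\label{commker}
|[L,P_\la](y,y')|\les\la\cdot\la^3\jp{\la(y-y')}^{-n}.
\end{equation}
In particular $P_\la$ is bounded in the norms $\|\cdot\|_{\la,\beta}$ for $0\leq\beta\leq1$. Since $[G,P_\la]\partial$ is bounded on $L^2$, the commutator $[L,P_\la]$ is also uniformly bounded from $H^1$ to $L^2$. By duality it is uniformly bounded from $L^2$ to $H^{-1}$.

\begin{lemma}\label{dyadic}
If $(\sigma,\beta)$ is admissible, then $\|u\|_{X^{\sigma,\beta}}^2\approx\sum_\la\la^{2\sigma}\|P_\la u\|_{\la,\beta}^2$.
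\end{lemma}

\begin{proof}
Let $\Pi_\nu$ be the spectral projection to $\nu\leq\Lambda<2\nu$. The statement is clear with $\Pi_\nu$ in place of $P_\la$. Let $\mathcal T$ be $P_\la\Pi_\nu$ or $\Pi_\nu P_\la$, and let $r$ be the frequency of the right factor divided by that of the left factor. By \eqref{sob}, $\mathcal T$ has norm $\les\min(r^2,r^{-1})$ on $L^2$. Next,
\[
LP_\la\Pi_\nu=P_\la\rho\,\Pi_\nu\Box+[L,P_\la]\Pi_\nu,\qquad
\Box\Pi_\nu P_\la=\Pi_\nu\rho^{-1}\big(P_\la L+[L,P_\la]\big).
\]
Multiplication by $\rho^{\pm1}$ is bounded on $H^{\pm1}$. So in both cases
\[
\|\Box\mathcal Tu\|\les\min(r,r^{-1})\|\Box u\|+\min(\la,\nu)\|u\| .
\]Thus $\mathcal T$ has norm $\les\min(r,1)$ between the dyadic norms with $\beta=1$. By interpolation its norm for general $\beta$ is $\les\min(r^{2-\beta},r^{\beta-1})$. Multiplied by $r^{-\sigma}$, this is summable over dyadic $r$, and Schur's test gives both inequalities.
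\end{proof}

\section{Triangle Comparison and Flux}

In this section $L^2$ norms are taken with Lebesgue measure. Let $|\xi|_x^2=h^{ij}(x)\xi_i\xi_j$. The triangle in $T^*_xM$ with sides $\xi,\eta,\xi+\eta$ has \emph{excess}
\[
E_x(\xi,\eta)=\tfrac12\big[(|\xi|_x+|\eta|_x)^2-|\xi+\eta|_x^2\big]=|\xi|_x|\eta|_x-h^{ij}(x)\xi_i\eta_j .
\]
Its flat comparison triangle has excess $E_0=|\xi||\eta|(1-\cos\angle(\xi,\eta))$. For a Euclidean unit vector $\omega$, let $V_\omega(x)=\nabla_\xi|\xi|_x\big|_{\xi=\omega}$ be the group velocity. Then
\begin{equation}\label{split}
|\xi|_x=V_\omega(x)\cdot\xi+E_x(\xi,\omega)/|\omega|_x .
\end{equation}

\begin{lemma}\label{triangle}
(i) $E_x=\Theta E_0$, where $\Theta(x,\xi,\eta)\approx1$ is homogeneous of degree zero in $\xi$ and in $\eta$. On the unit circles, all its derivatives in $(\xi,\eta)$ are bounded and Lipschitz in $x$.

(ii) If $\omega\neq\omega'$ and $e=(\omega-\omega')/|\omega-\omega'|$, then
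\[
(V_\omega(x)-V_{\omega'}(y))\cdot e\geq\tfrac12|\omega-\omega'|-C|x-y| .
\]
\end{lemma}

\begin{proof}
The areas of the two triangles differ by the factor $\det(h^{ij})^{1/2}$. That is,
\[
|\xi|_x^2|\eta|_x^2-(h^{ij}\xi_i\eta_j)^2=\det(h^{ij})\big(|\xi|^2|\eta|^2-(\xi\cdot\eta)^2\big).
\]
Therefore
\[
\Theta=\det(h^{ij})\,\frac{|\xi||\eta|+\xi\cdot\eta}{|\xi|_x|\eta|_x+h^{ij}\xi_i\eta_j}.
\]
This proves (i) for angles at most $3\pi/4$. For angles at least $\pi/2$, both excesses are comparable to $|\xi||\eta|$ and (i) is clear.

For (ii), the map $\omega\mapsto V_\omega(x)-\omega$ is $O(\epsilon_0)$ in $C^1$ on the circle, and $V_{\omega'}$ is Lipschitz in $x$.
\end{proof}

Let $0<\te\leq1$, and choose orthonormal coordinates. A symbol $m(\xi)$ is \emph{adapted to $(\la,\te)$} if it is supported where $|\xi|\approx\la$ and $|\xi_1|\les\la\te$, and if $|\partial_1^i\partial_2^jm|\les(\la\te)^{-i}\la^{-j}$. The flat majorant is
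\[
k_{\la,\te}(z)=\la^2\te\,(1+\la\te|z_1|+\la|z_2|)^{-20}.
\]
It has integral $\approx1$ and satisfies $k_{\la,\te}*k_{\la,\te}\les k_{\la,\te}$. It changes by a bounded factor if the axes are rotated by $O(\te)$. The kernel of an adapted symbol is $O(k_{\la,\te})$, even after multiplication by any power of $1+\la\te|z_1|+\la|z_2|$.

\begin{corollary}\label{kernels}
(i) Let $m,m'$ be adapted to $(\la_1,\te)$ and $(\la_2,\te)$, with supports making angles $O(\te)$. Then the inverse Fourier transform of $E_x(\xi,\eta)m(\xi)m'(\eta)$ is bounded by
\[
C\la_1\la_2\te^2\,k_{\la_1,\te}(z)\,k_{\la_2,\te}(z').
\]
(ii) Let $m$ be adapted to $(\la,\te)$ and supported within angle $O(\te)$ of $\omega$. Then the inverse Fourier transform $\mathcal K(x,z)$ of $E_x(\xi,\omega)m(\xi)/|\omega|_x$ satisfies
\[
|\mathcal K|+|\nabla_x\mathcal K|\les\la\te^2k_{\la,\te}(z).
\]
\end{corollary}

\begin{proof}
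On these supports $\te^{-2}(1-\cos\angle)$ obeys the bounds of an adapted symbol. By Lemma \ref{triangle}(i), so do $\Theta$ and $\nabla_x\Theta$. Integrate by parts.
\end{proof}

We next reduce $\Box$ to first order. If $c$ is Lipschitz, and $m$ is a scalar or $\ell^2$ valued symbol with $|\partial^\alpha m|\les\varrho^{-|\alpha|}$, then
\begin{equation}\label{comm}
\|[c,m(D)]\|_{L^2\to L^2}\les\varrho^{-1}\|\nabla c\|_{L^\infty}.
\end{equation}
Indeed, the frequencies of $c$ above $\varrho$ contribute $O(\varrho^{-1}\|\nabla c\|_{L^\infty})$ in $L^\infty$. For the rest of $c$, decompose the input into frequency squares of side $\varrho$. The outputs are almost orthogonal, and on each square the kernel gives the bound.

Let $A$ be the operator with symbol $|\xi|_x$, with $x$ placed on the left. Let $\tilde A=A\chi(D/\la)$, where $\chi\geq0$ is an annular cutoff equal to one on the frequencies considered. Expanding in a Fourier series in $\xi$ writes $\tilde A$ as a rapidly convergent sum of terms $\la c_j(x)m_j(D/\la)$. So \eqref{comm} gives
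\begin{equation}\label{calc}
\|[\tilde A,m(D)]\|\les\la/\varrho,\qquad\|\tilde A-\tilde A^*\|\les1,\qquad\|(\tilde A^2-H)u\|\les\la\|u\|,
\end{equation}
the last for $u$ with such frequencies. Also $\|\tilde A-|D|\chi(D/\la)\|\les\epsilon_0\la$.

A \emph{wave} is a function of frequency $\la>1$ with Fourier support in $|\xi|/2\leq-\tau\leq2|\xi|$. Its \emph{error} is $f=(i\partial_t-A)u$. An \emph{atom of modulation} $d\geq1$ is a wave with
\[
\|u\|\leq d^{-1/2},\qquad\|u\|_{\la,1}\leq d^{1/2}.
\]

\begin{lemma}\label{half}
A wave satisfies $\|f\|\les\|u\|_{\la,1}$ and $\big|\frac d{dt}\|u(t)\|^2\big|\les\|u(t)\|^2+\|u(t)\|\|f(t)\|$. In particular, an atom satisfies $\sup_t\|u(t)\|\les1$.
\end{lemma}

\begin{proof}
We have $(i\partial_t+\tilde A)f=-\Box u+(H-\tilde A^2)u$. Since $A$ does not depend on $t$, we have $-\tau\gtrsim\la$ on the Fourier support of $f$. Moreover $\mathrm{Re}\,(\tilde Af,f)\geq-C\epsilon_0\la\|f\|^2$. Thus $\la\|f\|\les\|\Box u\|+\la\|u\|$. The second claim follows from \eqref{calc}, and the third by integration.
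\end{proof}

Let $S_\ka$ be multipliers which are homogeneous of degree zero in $\xi$ and smooth at the angular scale $\vt$. Suppose they are supported within angle $\vt$ of directions $\omega_\ka$, with bounded overlap. For a wave $u$ put
\[
u_\ka=S_\ka u,\qquad f_\ka=(i\partial_t-A)u_\ka,\qquad m_\ka=|f_\ka|+\la^{-1}|\Box u_\ka|+\vt^{-1}|u_\ka| .
\]

\begin{lemma}\label{sector}
At each time,
\begin{gather}
\sum_\ka\|m_\ka(t)\|^2\les\|f(t)\|^2+\la^{-2}\|\Box u(t)\|^2+\vt^{-2}\|u(t)\|^2,\label{sq}\\
|f_\ka|+\la^{-1}|\Box u_\ka|\les k_{\la,\vt}*m_\ka,\label{dom}
\end{gather}
where the second coordinate axis is along $\omega_\ka$. In the bound \eqref{sq} for the $f_\ka$ alone, the term $\Box u$ is not needed.
\end{lemma}

\begin{proof}
Write $H=-h^{ij}\partial_i\partial_j+b^j\partial_j$ with $b^j\in L^\infty$. Then \eqref{sq} follows from \eqref{comm} and \eqref{calc} with $\varrho=\la\vt$.

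For \eqref{dom}, take an adapted multiplier $\tilde S$ with $\tilde Su_\ka=u_\ka$, and call its kernel $\tilde s$. Let $A_x$ be the multiplier obtained by freezing the symbol at $x$. Then
\[
(f_\ka-\tilde Sf_\ka)(x)=\int\tilde s(x-y)\,\big((A_y-A_x)u_\ka\big)(y)\,dy .
\]
The last factor is $O(\la|x-y|)\,(k_{\la,\vt}*|u_\ka|)(y)$, and $|z||\tilde s(z)|\les(\la\vt)^{-1}k_{\la,\vt}(z)$. This proves the bound for $f_\ka$. The second order part of $H$ is treated in the same way. The first order part is $O(\la\,k_{\la,\vt}*|u_\ka|)$.
\end{proof}

We come to the key step. For an interval $I$ of length $\te\leq1$ and a wave $u$ with error $f$, let
\[
N_I(u)^2=\int_I\big(\te^{-1}\|u(t)\|^2+\|u(t)\|\|f(t)\|\big)\,dt .
\]
By Lemma \ref{half}, $\sup_I\|u(t)\|\les N_I(u)$.

\begin{lemma}\label{flux}
There are constants $K\geq10$ and $c>0$ with the following property. Let $u,v$ be waves of frequencies $\la_1\geq\la_2$, whose spatial frequencies lie within angle $\vt$ of $\omega$ and $\omega'$. Suppose that $\te:=K\vt\leq\min(1,|\omega-\omega'|)$, and let $e$ be as in Lemma \ref{triangle}. Then for $|I|=\te$,
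\[
\int_I\iint_{|x-y|\leq c\te}\frac{\la_2\te\,|u(t,x)|^2|v(t,y)|^2}{\jp{\la_2\te\,(x-y)\cdot e}^{2}}\,dx\,dy\,dt\les\te^{-1}N_I(u)^2N_I(v)^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{split},
\[
\partial_tu+V_\omega\cdot\nabla u=-iRu-if .
\]
Here $R$ has the kernel $\mathcal K(x,x-x')$ of Corollary \ref{kernels}(ii), with parameters $(\la_1,\vt)$ and a real cutoff. In particular $\mathcal K(x,-z)=\overline{\mathcal K(x,z)}$. For a real Lipschitz function $\varphi$ with $|\varphi|\leq2$, we get
\begin{equation}\label{mass}
\frac d{dt}\int\varphi|u|^2=\int(V_\omega\cdot\nabla\varphi)|u|^2+\mathcal R+O\big(\|u(t)\|^2+\|u(t)\|\|f(t)\|\big),
\end{equation}
where
\[
\mathcal R=\frac1i\iint(\varphi(x)-\varphi(x'))\,\mathcal K(x,x-x')\,u(x')\overline{u(x)}\,dx\,dx' .
\]
We used the bound on $\nabla_x\mathcal K$ to put $\mathcal K(x,x-x')-\mathcal K(x',x-x')$ into the error term.

Let $\ell=(\la_2\vt)^{-1}$. Let $\psi$ be a cutoff at scale $c\te$, equal to one for $|z|\leq c\te$ and to zero for $|z|\geq2c\te$. Put
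\[
a(z)=\arctan(z\cdot e/\ell),\qquad w(z)=\ell^{-1}\jp{z\cdot e/\ell}^{-2},\qquad\Phi=\psi^2a,
\]
so that $\nabla a=we$. Write $\Phi(z)-\Phi(z')$ as $\psi(z)\psi(z')(a(z)-a(z'))$ plus a bounded multiple of $\psi(z)-\psi(z')$. This gives
\[
|\Phi(z)-\Phi(z')|\les|z-z'|\Big[(\psi\sqrt w)(z)\,(\psi\sqrt w)(z')\,\jp{(z-z')/\ell}^2+(c\te)^{-1}\Big].
\]
Since $\ell\geq(\la_1\vt)^{-1}$, we have $\int|z|\jp{z/\ell}^2k_{\la_1,\vt}\les(\la_1\vt)^{-1}$. So for $\varphi=\Phi(\cdot-y)$, Corollary \ref{kernels}(ii) and Schur's test give
\[
|\mathcal R|\leq C\vt\int(\psi^2w)(x-y)|u(x)|^2dx+Cc^{-1}\|u(t)\|^2,
\]
where $C$ does not depend on $K$ or $c$. The same holds for $v$, whose error we call $g$.

Now consider
\[
\mathcal M(t)=\iint\Phi(x-y)|u(t,x)|^2|v(t,y)|^2dx\,dy .
\]
Apply \eqref{mass} in each variable, and use Lemma \ref{triangle}(ii) on the support of $\psi$. We obtain
\begin{align*}
\mathcal M'(t)\geq{}&\big(\tfrac12\te-Cc\te-C\vt\big)\iint(\psi^2w)(x-y)|u(x)|^2|v(y)|^2\\
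&-C_c\Big(\te^{-1}\|u(t)\|^2\|v(t)\|^2+\|u(t)\|\|f(t)\|\|v(t)\|^2+\|v(t)\|\|g(t)\|\|u(t)\|^2\Big).
\end{align*}
Choose $c$ small and $K$ large, so that the first bracket is at least $\te/4$. Then integrate over $I$, using $|\mathcal M|\les N_I(u)^2N_I(v)^2$.
\end{proof}

From now on $K$ is fixed, and constants may depend on it.

\section{Products}

The goal of this section is the following estimate and its consequence, Theorem \ref{algebra}.

\begin{theorem}\label{product}
Let $|\beta-\frac12|\leq\delta$. Let $u,v$ have frequencies $\la_1\geq\la_2$, and put $\mu=\min(\la_0,\la_2)$. Then
\[
\|P_{\la_0}(uv)\|_{\la_0,\beta}\les\la_2\,\mu^{10\delta}\,\|u\|_{\la_1,\beta}\,\|v\|_{\la_2,\frac12-\delta}.
\]
\end{theorem}

The left side vanishes unless $\la_0\approx\la_1$ or $\la_0\les\la_1\approx\la_2$. In both cases
\begin{equation}\label{freq}
\mu\la_1\approx\la_0\la_2,\qquad 1\les\la_1/\la_0\les\la_2 .
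\end{equation}
We first decompose the factors.

\begin{lemma}\label{atoms}
Let $w$ have frequency $\la$, and let $\|w\|_{\la,\beta}\leq1$ with $|\beta-\frac12|\leq\delta$. Let $1\leq D\leq\la$. Then $w$ is the sum of the following functions:

(i) $O(\log2D)$ terms, each $O(D^\delta)$ times an atom of modulation at most $D$, or the conjugate of such a term;

(ii) a function $w^\sharp$ of frequency $\la$ with $\|(D+|\Box|/\la)^\beta w^\sharp\|\les1$.

\noindent Moreover $\sup_t\|w(t)\|\les\la^\delta\log2\la$.
\end{lemma}

\begin{proof}
For bounded $\la$ take $w^\sharp=w$. Otherwise write $w=(P_++P_-+P_e)w$, with smooth multipliers at scale $\la$. Here $P_+$ produces waves, $P_-$ produces their conjugates, and $P_e$ is supported where $|\tau|/|\xi|\notin[2/3,3/2]$.

The flat wave operator is elliptic on the support of $P_e$, and $\epsilon_0$ is small. Hence $\la\|P_ew\|\les\|w\|_{\la,1}$. By interpolation, $P_ew$ satisfies the bound in (ii).

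Let $w_d$ be the spectral projection of $w$ to $d\leq\jp{\Box/\la}<2d$. For dyadic $d\leq D$, the functions $P_\pm w_d$ are $O(d^{1/2-\beta})$ times atoms or conjugates of atoms. The terms $P_\pm\sum_{d>D}w_d$ satisfy the bound in (ii).

For the last claim take $D=\la$. Use Lemma \ref{half} for the atoms, and Bernstein's inequality in time for $w^\sharp$.
\end{proof}

To use the pointwise bounds we need a norm which depends only on absolute values. Let
\[
\|F(t)\|_*=\|k_{\la_0,1}*|F(t)|\,\|_{L^2(\RR^2)},
\]
and let $\|F\|_*$ be its $L^2$ norm in time. By \eqref{commker},
\begin{equation}\label{star}
\|P_{\la_0}F\|\les\|F\|_*,\qquad\|P_{\la_0}F\|_{\la_0,1}\les\|F\|_*+\la_0^{-1}\|\Box F\|_* .
\end{equation}

\begin{lemma}\label{CS}
Let $k_j=k_{\la_j,\te}$, $j=1,2$, in the same coordinates. For nonnegative functions $F,G$ on $\RR^2$,
\begin{gather*}
\|(k_1*F)(k_2*G)\|_*^2\les\iint F(x)^2G(y)^2\,W(x-y)\,dx\,dy,\\
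W(z)=\la_2\te\jp{\la_2\te z_1}^{-10}\cdot\mu\jp{\mu z_2}^{-10}.
\end{gather*}
The same holds with $F$ in place of $k_1*F$. In particular, in both cases,
\begin{equation}\label{crude}
\|(k_1*F)(k_2*G)\|_*\les(\mu\la_2\te)^{1/2}\|F\|_{L^2}\|G\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Bound each kernel by a product of one dimensional kernels $r\jp{rz_i}^{-10}$. Young's inequality removes the $z_1$ factor of $k_{\la_0,1}$. Call its $z_2$ factor $n$. By the Cauchy--Schwarz inequality,
\[
\big(n*[(k_1*F)(k_2*G)]\big)^2\les(n*k_1*F^2)\,(n*k_2*G^2).
\]
Now integrate. In each variable, a convolution of these kernels is bounded by the widest one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Normalize both norms on the right to one. By Lemma \ref{atoms},
\[
\sup_t\|v(t)\|\les B:=\la_2^\delta\log2\la_2 .
\]
If $\mu<\la_2^{1/2}$, then $\mu=\la_0$, and Bernstein's inequality gives
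\[
\|P_{\la_0}(uv)\|_{\la_0,\beta}\les\la_0^{1+\beta}\|uv\|_{L^2_tL^1_x}\les\la_0^{1+\beta}B\les\la_2 .
\]
So assume $\mu\geq\la_2^{1/2}$. It is then enough to prove the bound $\la_2^{1+5\delta}$. Decompose $u$ and $v$ by Lemma \ref{atoms}, with $D=\la_2$ for both.

\medskip\noindent\emph{Case 1: $u^\sharp$ and $v$.} Let $\mathcal Tw=P_{\la_0}(v\tilde Pw)$, where $\tilde P$ is a multiplier at scale $\la_1$ with $\tilde Pu^\sharp=u^\sharp$. Expand $\Box(v\tilde Pw)$ by \eqref{null}. Each derivative of $v$ costs $\la_2$, so \eqref{star} and \eqref{crude} with $\te=1$ give
\[
\|\mathcal Tw\|\les(\mu\la_2)^{1/2}B\|w\|,\qquad
\|\mathcal Tw\|_{\la_0,1}\les(\mu\la_2)^{1/2}B\,\frac{\la_1}{\la_0}\,\|(\la_2+|\Box|/\la_1)w\| .
\]
By interpolation and \eqref{freq},
\[
\|\mathcal Tu^\sharp\|_{\la_0,\beta}\les(\mu\la_2)^{1/2}(\la_1/\la_0)^\beta B\les\la_2^{1+\delta}B .
\]

In the other two cases we split the product into functions $F$ which satisfy, for some $\la_2^{-1/3}\leq\te\leq1$,
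\begin{equation}\label{piece}
\|F\|_*\les\mu^{1/2}\te^{-1},\qquad\|\Box F\|_*\les\la_1\la_2\te^2\cdot\mu^{1/2}\te^{-1}.
\end{equation}
Put $q=\la_1\la_2\te^2/\la_0$, so that $1\les q\les\la_2^2$. By \eqref{star}, interpolation and \eqref{freq}, such an $F$ obeys
\begin{equation}\label{gain}
\|P_{\la_0}F\|_{\la_0,\beta}\les\mu^{1/2}\te^{-1}q^\beta\approx\la_2\,q^{\beta-1/2}\les\la_2^{1+2\delta}.
\end{equation}

\medskip\noindent\emph{Case 2: an atom $u$ and $v^\sharp$.} Here $\|v^\sharp\|\les\la_2^{\delta-1/2}$ and $\sup_t\|v^\sharp(t)\|\les\la_2^\delta$. Also $\sup_t\|u(t)\|\les1$ and $\|\Box u\|\les\la_1\la_2^{1/2}$. Use \eqref{null}, and \eqref{crude} with $\te=1$. In the term $v^\sharp\Box u$ put $v^\sharp$ in $L^\infty_tL^2_x$, and in the other terms put it in $L^2$. This shows that $F=\la_2^{-\delta}uv^\sharp$ satisfies \eqref{piece} with $\te=1$. Conjugates of atoms are treated alike.

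\medskip\noindent\emph{Case 3: two atoms.} Let $u,v$ be atoms with errors $f,g$, and let $d\leq\la_2$ be the larger of their modulations. We treat $uv$. The argument for $u\bar v$ differs only in the sign of $E_x$, and the remaining products are conjugates of these. Put
\[
\te_0=(d/\la_2)^{1/3}.
\]

We use a Whitney decomposition in angle. Take a partition of unity $S^\vt_\ka$ at each dyadic scale $\vt$, and let $B_\vt(\xi,\eta)$ be the sum of $S^\vt_\ka(\xi)S^\vt_{\ka'}(\eta)$ over $|\omega_\ka-\omega_{\ka'}|\leq4K\vt$. Then $B_\vt=1$ for $K\vt\geq1$. Expanding $B_{2\vt}-B_\vt$ in both partitions leaves only pairs with $K\vt\leq|\omega_\ka-\omega_{\ka'}|\leq10K\vt$. Telescoping, we write $uv$ as a sum of $O(\log2\la_2)$ functions
\[
F=\sum_{(\ka,\ka')}\pm u_\ka v_{\ka'},\qquad\te=K\vt,\qquad\te_0\leq\te\leq1 .
\]
The multipliers are as in Lemma \ref{sector}. Each sector is paired with boundedly many others, all at angle $O(\te)$. The pairs satisfy $|\omega_\ka-\omega_{\ka'}|\geq\te$, except in one function $F$, for which $\te\approx\te_0$. (If $\te_0\approx1$, only this last function is needed.)

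For a separated pair take the first axis along $e$. For the other pairs take it orthogonal to $\omega_\ka$. We claim that
\begin{equation}\label{claim}
\mathcal B:=\Big\|\sum_{(\ka,\ka')}(k_1*|u_\ka|)(k_2*|v_{\ka'}|)\Big\|_*\les\mu^{1/2}\te^{-1}.
\end{equation}

If $\te\approx\te_0$, use \eqref{crude} and the Cauchy--Schwarz inequality in $\ka$. Put the atom of modulation $d$ in $L^2$ and the other in $L^\infty_tL^2_x$. This gives
\[
\mathcal B\les(\mu\la_2\te_0/d)^{1/2}=\mu^{1/2}\te_0^{-1}.
\]

For separated pairs, divide $\RR$ into intervals $I$ of length $\te$. Since $\mu\te\geq\la_2^{1/6}$ and $\la_2\te^2\geq\la_2^{1/3}$, we have $W(z)\les\mu$ for $|z|>c\te$. So Lemmas \ref{CS} and \ref{flux} give
\[
\int_I\|(k_1*|u_\ka|)(k_2*|v_{\ka'}|)(t)\|_*^2\,dt\les\mu\te^{-1}N_I(u_\ka)^2N_I(v_{\ka'})^2 .
\]
By Lemma \ref{sector}, $\sum_\ka N_I(u_\ka)^2\les N_I(u)^2$, and likewise for $v$. Summing by the Cauchy--Schwarz inequality,
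\[
\mathcal B^2\les\mu\te^{-1}\sum_IN_I(u)^2N_I(v)^2 .
\]
By Lemma \ref{half}, $\sup_IN_I(v)^2\les1$ and $\sum_IN_I(u)^2\les\te^{-1}$. This proves \eqref{claim}, and with it the first bound in \eqref{piece}.

For the second bound, apply \eqref{null} to $u_\ka v_{\ka'}$. In the null form substitute
\[
\partial_tu_\ka\,\partial_tv_{\ka'}=-(Au_\ka)(Av_{\ka'})-(Au_\ka)g_{\ka'}-if_\ka\,\partial_tv_{\ka'} .
\]
The first term on the right combines with $-h^{ij}\partial_iu_\ka\partial_jv_{\ka'}$ into the bilinear operator with symbol $-E_x(\xi,\eta)$. Let $n_{\ka'}$ be the analogue of $m_\ka$ for $v$. By Corollary \ref{kernels}(i) and \eqref{dom},
\begin{align*}
|\Box(u_\ka v_{\ka'})|\les{}&\la_1\la_2\te^2(k_1*|u_\ka|)(k_2*|v_{\ka'}|)\\
&+(k_1*m_\ka)\,k_2*\big(|\partial_tv_{\ka'}|+\la_1|v_{\ka'}|\big)+\la_1(k_1*|u_\ka|)(k_2*n_{\ka'}).
\end{align*}
The first line is handled by \eqref{claim}. For the second line, \eqref{sq} and Lemma \ref{half} give
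\[
\sum_\ka\|m_\ka\|^2+\sum_{\ka'}\|n_{\ka'}\|^2\les d+\te^{-2}\les\la_2\te,
\]
because $1\leq d\leq\la_2\te^3$. Also $\sup_t\|\partial_tv(t)\|\les\la_2$. By \eqref{crude}, the second line contributes at most
\[
C(\mu\la_2\te)^{1/2}\la_1(\la_2\te)^{1/2}=C\la_1\la_2\te\,\mu^{1/2}.
\]
This proves \eqref{piece}.

\medskip
Finally, add \eqref{gain} over the angles and over the terms of Lemma \ref{atoms}. The total is $O(\la_2^{1+4\delta}\log^32\la_2)=O(\la_2^{1+5\delta})$.
\end{proof}

\begin{theorem}\label{algebra}
On a closed surface with a Lipschitz metric,
\begin{align}
\|uv\|_{X^s}&\les\|u\|_{X^s}\|v\|_{X^{s'}}+\|u\|_{X^{s'}}\|v\|_{X^s},\label{XX}\\
\|uF\|_{Y^s}&\les\|u\|_{X^{s'}}\|F\|_{Y^s}+\|u\|_{X^s}\|F\|_{Y^{s'}}.\label{XY}
\end{align}
The same holds with $s$ replaced by $s'$.
\end{theorem}

\begin{proof}
We work on $\RR^2$ and use Lemma \ref{dyadic}. Put $\epsilon=s'-1-10\delta>0$.

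For \eqref{XX} apply Theorem \ref{product} with $\beta=b$, and measure the factor of lower frequency in $X^{s'}$. Each term then carries the coefficient $(\la_0/\la_1)^s\la_2^{-\epsilon}$, which is summable.

For \eqref{XY} we estimate $uw$ for $w\in X^{1-s,1-b}$, using $\beta=1-b=\frac12-\delta$. Write $uw=G_1+G_2$, where $G_1$ collects the terms with $\la_0\approx\la_1$.

Measure $G_1$ in $X^{1-s,1-b}$ and $u$ in $X^{s'}$. The coefficient is $\la_2^{-\epsilon}$ if $u$ has the lower frequency. It is $\la_1^{-\epsilon}(\la_2/\la_1)^{s+10\delta}$ if $w$ has the lower frequency.

In $G_2$ we have $\la_0\ll\la_1\approx\la_2$. Measure $G_2$ in $X^{1-s',1-b}$ and $u$ in $X^s$. The coefficient is $\la_0^{-\epsilon}$, and the sum over $\la_1$ converges by the Cauchy--Schwarz inequality.

Since $Y^s$ and $Y^{s'}$ are the duals of $X^{1-s,1-b}$ and $X^{1-s',1-b}$, we get \eqref{XY}. Nowhere did we use that $s'$ is strictly less than $s$.
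\end{proof}

\section{Well-Posedness}

We return to the closed surface $M$. Smooth targets require one more estimate.

\begin{lemma}\label{moser}
If $G\in C_c^\infty(\RR^m)$, then $u\mapsto G(u)-G(0)$ maps $\RR^m$ valued functions in $X^s$ to $X^s$. It is bounded and Lipschitz on bounded sets.
\end{lemma}

\begin{proof}
Let $\|u\|_{X^s}\leq A_0$ and $p\in\RR^m$. Split $u=u_<+u_>$ spectrally at $\Lambda=R$, where $R^{s-s'}=\jp{p}$. Then $w=ip\cdot u_>$ satisfies $\|w\|_{X^{s'}}\les A_0$. By \eqref{XX} and induction,
\[
\|w^n\|_{X^s}\leq n\,(C\|w\|_{X^{s'}})^{n-1}\|w\|_{X^s}.
\]
So $\|e^w-1\|_{X^s}\leq C(A_0)\jp p$. Next, $\|u_<\|_{H^2}\les R^2A_0$. Since $H^2\subset W^{1,4}$ in three dimensions, the $H^2$ norm of $e^{ip\cdot u_<}-1$ grows at most polynomially in $p$.

By \eqref{embed} and \eqref{XX}, $\|e^{ip\cdot u}-1\|_{X^s}$ also grows at most polynomially. Integration against $\hat G(p)$ proves boundedness. For the Lipschitz bound, write $G(u)-G(v)=(u-v)\cdot\int_0^1\nabla G(v+r(u-v))\,dr$ and use \eqref{XX}.
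\end{proof}

Embed $N$ in $\RR^m$. \emph{Data} are pairs $(u_0,u_1)\in H^s\times H^{s-1}(M,\RR^m)$ such that $u_0$ takes values in $N$ and $u_1\in T_{u_0}N$ almost everywhere.

\begin{theorem}\label{closed}
Let $M$ be a closed surface with a Lipschitz metric, let $N$ be a smooth closed Riemannian manifold, and let $1<s<3/2$. For every $A_0$ there is $T>0$ with the following property. All data of norm at most $A_0$ give rise to a wave map
\[
u\in X_T\subset C([-T,T],H^s)\cap C^1([-T,T],H^{s-1})
\]
with values in $N$. It is unique in $X_T$, and it is a Lipschitz function of the data.
\end{theorem}

\begin{proof}
Let $\jmath$ be the reflection in the normal fibres of a tubular neighbourhood of $N$. As in \cite[Section 4.1]{He}, give $\RR^m$ a metric which is Euclidean outside a compact set, induces the given metric on $N$, and is invariant under $\jmath$ near $N$. Then $N$ is totally geodesic. We solve \eqref{WM} for this target, so that $\Gamma\in C_c^\infty(\RR^m)$.

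For $u,v\in X^s$, let $u^>$ and $v^>$ be the projections to $\sqrt H>R$, and write
\[
Q(u,v)=Q(u^>,v^>)+Q^\flat .
\]
We have $\|u^>\|_{X^{s'}}\leq R^{s'-s}\|u\|_{X^s}$. So \eqref{null} and Theorem \ref{algebra} give
\[
\|Q(u^>,v^>)\|_{Y^s}\les R^{s'-s}\|u\|_{X^s}\|v\|_{X^s}.
\]
Each term of $Q^\flat$ contains a finite sum of eigenfunctions. Their gradients lie in $W^{1,p}$ for all $p<\infty$, and are therefore multipliers of $H^{s-1}$. Hence
\[
\|Q^\flat\|_{L^\infty_tH^{s-1}}\leq C_R\|u\|_{X^s}\|v\|_{X^s}.
\]
By Theorem \ref{algebra} and \eqref{embed}, functions in $X^s$ multiply both $Y^s$ and $L^\infty_tH^{s-1}$. By density of $H^2$ in $X^s$, all these products agree with the pointwise ones.

Let $\mathcal N(u)$ be the nonlinear term in \eqref{WM}. By Lemma \ref{moser} and the last inclusion in \eqref{embed}, on the ball of radius $A_1$ in $X_T$ we get
\[
\|\mathcal N(u)-\mathcal N(v)\|_{Y_T}\leq C(A_1)\big(R^{s'-s}+C_RT^{1/2}\big)\|u-v\|_{X_T}.
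\]
Take $A_1$ to be a large multiple of $A_0$, then $R$ large, and then $T$ small. By Lemma \ref{linear} the iteration map is a contraction. This gives existence and Lipschitz dependence. The same inequality on successive short intervals gives uniqueness.

It remains to see that $u$ stays in $N$. We have $u\in H^1\cap L^\infty$ and $\Box u\in L^1$. So the weak equation may be tested against bounded $H^1$ functions, and the chain rule holds. Thus $\jmath\circ u$ solves \eqref{WM} as long as the continuous map $u$ stays near $N$. It has the same data, and it lies in the solution space by Lemma \ref{moser}. By uniqueness $u=\jmath\circ u$ for as long as this is so. Hence $u$ never leaves $N$.
\end{proof}

Now let $\Omega$ be a smooth compact Riemannian surface with boundary. Its double $M$, with the smooth structure given by boundary normal coordinates, has a Lipschitz metric. Let $x\mapsto x^*$ be the reflection of $M$. Let $\iota$ be an isometry of $N$ with $\iota^2=\mathrm{id}$, and let $N_0$ be its fixed point set. The \emph{reflection} of a map $u$ on $\Omega$ is its extension to $M$ by $u(x^*)=\iota(u(x))$.

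\begin{theorem}\label{boundary}
Let $1<s<3/2$, and let $(u_0,u_1)$ be data on $\Omega$ with $u_0(\partial\Omega)\subset N_0$. There is a time $T>0$, depending only on the norm of the data, and a wave map
\[
u\in C([-T,T],H^s(\Omega))\cap C^1([-T,T],H^{s-1}(\Omega))
\]
with these data, such that $u(t,\partial\Omega)\subset N_0$ and $\partial_nu\perp N_0$ in the weak sense. It is unique among the solutions whose reflection lies in $X_T$. It depends on the data in a locally Lipschitz way.
\end{theorem}

For $\iota=\mathrm{id}$ this is the Neumann problem, with an arbitrary target. If $N$ is a symmetric space and $\iota$ is the geodesic symmetry at $p$, then $p$ is isolated in $N_0$. For $u_0|_{\partial\Omega}=p$ we therefore obtain the Dirichlet problem $u|_{\partial\Omega}=p$. This covers spheres and compact Lie groups.

\begin{proof}
Extend $u_0$ by reflection, and extend $u_1$ by $u_1(x^*)=d\iota(u_1(x))$. The two traces of $u_0$ agree, and $s<3/2$. So the extended data lie in $H^s\times H^{s-1}(M)$, and they are a locally Lipschitz function of the original data.

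Let $u$ be the solution given by Theorem \ref{closed}. The map $\iota(u(t,x^*))$ is a solution in $X_T$ with the same data, so it equals $u$. In particular $u(t,\partial\Omega)\subset N_0$.

A variation on $\Omega$ which is tangent to $N_0$ along the boundary extends by reflection to a variation on $M$. The first variation of the action on $M$ is twice that on $\Omega$, so the latter vanishes. This is the weak form of the equation together with the condition $\partial_nu\perp N_0$.

Conversely, any variation on $M$ is the sum of such a reflected variation and one of the opposite parity. The latter does not change the action of a reflected map to first order. So the reflection of a solution on $\Omega$ is a solution on $M$. Uniqueness and the dependence on the data now follow from Theorem \ref{closed}.
\end{proof}

\begin{remark}
Since $T$ depends only on the norm of the data, a solution can break down only if its $H^s\times H^{s-1}$ norm becomes unbounded, however close $s$ is to one. We do not reach $s=1$, because all dyadic angles contribute equally in \eqref{gain}. Time dependent metrics, and the Dirichlet problem for targets without a suitable involution, are not treated here.
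\end{remark}

\end{document}
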